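\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Uniqueness of the local Langlands correspondence]{Endoscopy, local factors, and the uniqueness\\ of the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over $2$-adic fields the standard desiderata do not characterize the local Langlands correspondence, even when they include all twisted endoscopic character identities and the $L$- and $\epsilon$-factors of every representation of the $L$-group. They do characterize it when $p$ is odd, and for every $p$ they determine it on inertia without any use of local factors.
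\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a finite extension $F$ of $\mb{Q}_p$. The local Langlands conjecture attaches to each irreducible smooth representation $\pi$ of $G(F)$ a parameter
\[L(\pi):W'_F\longrightarrow{}^LG,\]
taken up to conjugation by $\hat G$. This assignment is expected to have a long list of properties, and one would like the list to leave only one possibility for $L$. Two constructions could then be compared by checking the list for each of them.

For $GL_n$, Henniart [He] proved that the local factors of pairs single out the correspondence. Gan and Takeda [GT] and Gan and Tantono [GTan] characterized it for $GSp_4$ and its inner form by local factors and Plancherel measures. Lust [Lu] used these invariants to identify their packets with the depth zero packets of DeBacker and Reeder [DR]. For classical groups Arthur [Ar] uses twisted endoscopic transfer to $GL_n$. For $GSp_{2n}$, the packets constructed by Xu [Xu] are matched with parameters only up to a quadratic twist.

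For general $G$, Harris [Ha] collects the expected properties and points out that they are not known to characterize the correspondence; see also [Ka2, Question 2.1]. Bertoloni Meli and Youcis [BMY] characterize supercuspidal packets by endoscopy and the Scholze--Shin equations, for groups whose parameters, and those of their endoscopic groups, are determined by linear representations. For tame groups with $p$ prime to the order of the Weyl group, Cotner and Feng [CF] characterize the semisimple parameter on inertia by explicit forms of base change and descent. For non-singular representations they obtain it up to a bounded unramified extension.

We use the word \emph{correspondence} for a family of maps $L$, one for each reductive group over each finite extension of $\mb{Q}_p$, with the properties listed in Section 3. These are Borel's desiderata, compatibility with parabolic induction, stability, the generic packet conjecture, and all ordinary and twisted endoscopic character identities. Local factors of $\pi$ have been defined only in special cases, so we impose the strongest condition that any theory of them could give. Two correspondences \emph{have the same local factors} if
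\[r\circ L(\pi)\cong r\circ L'(\pi)\]
for all $G$, all $\pi$, and all representations $r$ of ${}^LG$. Our main result is that all of this is not enough.

\begin{theorem}
Let $p=2$ and let $L$ be a correspondence. There is a second correspondence $L'$, with the same local factors as $L$, such that $L'(\pi)\ne L(\pi)$ for a supercuspidal representation $\pi$ of $GSp_{16}(\mb{Q}_2)$.
\end{theorem}

The two also give the same Plancherel measures, formal degrees and Scholze--Shin equations, and the same prediction in the Kottwitz conjecture. They coincide on tame parameters, and on $GL_n$, $GSp_4$, and the symplectic, special orthogonal, unitary and exceptional groups. The existence of a correspondence for all groups is still conjectural, and we do not address it. We construct, unconditionally, an involution $\alpha$ of the set of parameters, and show that it carries any solution $L$ of the conjecture to another solution $L'=\alpha\circ L$.

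We also find how much the list does determine.

\begin{theorem}
Let $p$ be any prime and let $L$ and $L'$ be two correspondences.
\begin{itemize}
\item[(i)] For every $\pi$, the parameters $L(\pi)$ and $L'(\pi)$ become equivalent over an unramified extension of $p$-power degree. In particular they agree on $I_F\times SL_2(\mb{C})$.
\item[(ii)] If $L(\pi)$ is tame, or if $p$ does not divide the order of the Weyl group of $G$, then $L(\pi)=L'(\pi)$.
\item[(iii)] If $p$ is odd and $L$, $L'$ have the same local factors, then $L=L'$.
\end{itemize}
\end{theorem}

So the list together with local factors characterizes the correspondence exactly when $p\ne2$. For odd $p$ the local factors cannot be dropped, and the degree in (i) cannot be bounded; see Theorem 5.4.

The idea behind Theorem 1.1 is the following. Let $R_F$ be the closed subgroup of inertia generated by its Sylow pro-$17$ subgroups. A tower of cyclic extensions of $\mb{Q}_2$ cannot make $R_F$ smaller before it acquires the $17$th roots of unity, and by then the unramified quadratic character $\chi$ of $W_{\mb{Q}_2}$ has become trivial. The same obstruction, with $3$ in place of $17$, is familiar from the octahedral case of Artin's conjecture [Tu]. We twist a parameter with values in a spin group by $\chi$ whenever its orthogonal representation contains an odd number of $R_F$-constituents of one particular kind. This count is additive, so the twist commutes with endoscopy. The kind of constituent is chosen so that the twisted parameter is conjugate to the original one element by element. That spin groups admit such pairs of homomorphisms goes back to Larsen [Lar]; for Weil groups see Chenevier and Gan [CG] and Matringe [Ma]. The new point is that such pairs can be exchanged coherently across all groups and fields.

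The proof of Theorem 1.2 combines induction on endoscopic groups, as in [BMY], with induction along cyclic extensions, as in the work on $GL_n$ in [BHK] and [Sc]. A fixed point argument then disposes of the central twist that these inductions leave undetermined.

Section 2 contains the facts on Weil groups that we need, and Section 3 the definition of a correspondence. In Section 4 we construct $\alpha$ and show that it commutes with endoscopy. Theorem 1.1 is proved in Section 5, and Theorem 1.2 in Sections 6 and 7.

\section{Parameters}

\subsection{Notation}

All fields are finite extensions of $\mb{Q}_p$ in a fixed algebraic closure. We write $W_F\supset I_F\supset P_F$ for the Weil, inertia and wild inertia groups, and $W'_F=W_F\times SL_2(\mb{C})$. The residue field of $F$ has $q_F=p^{f_F}$ elements. Define $d:W_{\mb{Q}_p}\to\mb{Z}$ by letting $w$ act on $\bar{\mb{F}}_p$ as the $p^{d(w)}$-th power map, and extend $d$ trivially to $SL_2(\mb{C})$. Thus $d(W_F)=f_F\mb{Z}$.

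Given $G$, let $\mf{g}$ be the Lie algebra of the derived group of $\hat G$. Let $\ms{G}$ and $\ms{G}_{ad}$ be the simply connected and adjoint groups with Lie algebra $\mf{g}$. The map $\ms{G}\to\hat G$ is left out of the notation. A parameter $\phi$ defines an action of $W'_F$ on $\mf{g}$, $\ms{G}$ and $\ms{G}_{ad}$. Let $\Gamma_\phi$ be the image of $W_F$ in $\mr{Aut}(\mf{g})$. We call $\phi$ \emph{tame} if $P_F$ acts trivially on $\mf{g}$, and \emph{tempered} if $\Gamma_\phi$ is bounded. Accordingly, a tempered representation is one that is tempered in the usual sense after twisting by a character. Representations of ${}^LG$ are algebraic representations of a finite Galois form of ${}^LG$.

The infinitesimal parameter of $\phi$ is $\lambda_\phi(w)=\phi(w,\mr{diag}(|w|^{1/2},|w|^{-1/2}))$. The next lemma is well known.

\begin{lemma}
A tempered parameter is determined up to equivalence by its infinitesimal parameter.
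\end{lemma}

\begin{proof}
By [GR, Prop. 2.2], $\phi$ is determined by the pair $(\lambda,e)$, where $\lambda=\lambda_\phi$ and the nilpotent element $e$ lies in $\mf{v}=\{X\in\mf{g}:\lambda(w)X=|w|X\}$. As $\Gamma_\phi$ is bounded, $\mf{g}^\lambda$ and $\mf{v}$ are the weight spaces of weights $0$ and $2$ in the $SL_2$-module $\mf{g}^{\Gamma_\phi}$. Hence $[\mf{g}^\lambda,e]=\mf{v}$, and $e$ lies in the unique open orbit of the centralizer of $\lambda$ on $\mf{v}$.
\end{proof}

We will use two lifting theorems. A projective representation of $\mr{Gal}(\bar F/F)$ lifts to a linear one, by Tate [Se2, \S6]. A parameter lifts along any surjection of dual groups whose kernel is a central torus, by Labesse [Lab].

\subsection{The subgroup $R_F$}

Until the end of Section 5 we fix a power $N$ of $p$ and a prime $\ell$.
\begin{itemize}
\item If $p=2$, let $N=2$ and $\ell=17$. Then $p$ has order $8$ modulo $\ell$.
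\item If $p$ is odd, let $N=p^j$ with $j\ge1$, and let $\ell$ divide the value at $p$ of the $N$th cyclotomic polynomial. That value is $1$ modulo $p$, so $\ell\ne p$ and $p$ has order $N$ modulo $\ell$.
\end{itemize}
In both cases $\ell$ is odd. We call $F$ \emph{active} if $N\nmid f_F$. For active $F$ we have $q_F\not\equiv1$ modulo $\ell$, and if $p$ is odd then also $q_F^2\not\equiv1$. For inactive $F$, $d$ vanishes modulo $N$ on $W_F$.

Let $R_F$ be the closed subgroup generated by the Sylow pro-$\ell$ subgroups of $I_F$. It is normal in $W_F$.

\begin{lemma}
\begin{itemize}
\item[(i)] A character of $R_F$ has $\ell$-power order, and conjugation by $w\in W_F$ raises it to the power $p^{d(w)}$.
\item[(ii)] If $K\supset F$ and $R_F\subset W_K$, then $R_K=R_F$. This is the case when $F$ is active and $K/F$ is abelian.
\item[(iii)] A continuous homomorphism from $R_F$ to $PGL(V)$, $PSp(V)$ or $O(V)/\{\pm1\}$ lifts to $SL(V)$, $Sp(V)$ or $O(V)$. In the last two cases the lift is unique.
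\end{itemize}
\end{lemma}

\begin{proof}
(i) The image of a character is generated by elements of $\ell$-power order. So the character factors through the image of $R_F$ in $I_F/P_F$, on which $w$ acts as stated.

(ii) If $R_F\subset W_K$, then $I_F$ and $I_K$ have the same Sylow pro-$\ell$ subgroups. The restriction $\eta$ to $R_F$ of a character of $W_F$ satisfies $\eta^{q_F}=\eta$ by (i), so it is trivial when $F$ is active.

(iii) The group $I_F$ has cohomological dimension one [Se1, II.3.3], so extensions of its closed subgroup $R_F$ by finite abelian groups split. Uniqueness follows from (i).
\end{proof}

Let $\kappa=\mb{F}_p(\mu_\ell)$ and $\Delta=\mu_\ell\rtimes\mr{Gal}(\kappa/\mb{F}_p)$. For $i=\pm1$ let $\kappa(i)$ be the $\Delta$-module $\kappa$ on which $t\in\mu_\ell$ acts as multiplication by $t^i$. Put $A=\kappa(1)$ if $p=2$, and $A=\kappa(1)\oplus\kappa(-1)$ if $p$ is odd.

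\begin{lemma}
There is a continuous surjection $\mr{Gal}(\bar{\mb{Q}}_p/\mb{Q}_p)\to A\rtimes\Delta$ under which $R_{\mb{Q}_p}$ has image $A\rtimes\mu_\ell$.
\end{lemma}

\begin{proof}
The field $K=\mb{Q}_p(\mu_\ell,p^{1/\ell})$ has Galois group $\Delta$. Its group $U$ of principal units is an equivariant direct factor of $K^\times$, and $U\otimes_{\mb{Z}_p}\mb{Q}_p$ is the regular representation of $\Delta$. So every simple $\mb{F}_p[\mu_\ell]$-module occurs in $U/U^p$. The isotypic part of type $\kappa(i)$ is a $\Delta$-stable summand. It is a $\kappa$-vector space with a semilinear Galois action, hence a sum of copies of the $\Delta$-module $\kappa(i)$. For odd $p$ we have $\kappa(1)\not\cong\kappa(-1)$, since $p$ has odd order modulo $\ell$. Therefore $A$ is a quotient of $K^\times$.

Class field theory now gives a Galois group over $\mb{Q}_p$ that is an extension of $\Delta$ by $A$. It splits, because $A^{\mu_\ell}=0$ and $\ell\ne p$ force $H^2(\Delta,A)=0$. The image of $R_{\mb{Q}_p}$ is the normal closure of $\mu_\ell$, which is $A\rtimes\mu_\ell$.
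\end{proof}

\subsection{Two representations}

Suppose $p=2$, so that $A=\mb{F}_{256}$. Give $\mb{C}^{17}$ an orthonormal basis $(e_t)_{t\in\mu_{17}}$. Let $a\in A$, $u\in\mu_{17}$ and the Frobenius $f\in\mr{Gal}(\kappa/\mb{F}_2)$ act by
\begin{equation}\label{eq:J}
a\,e_t=(-1)^{\mr{Tr}(a/t)}e_t,\qquad u\,e_t=e_{ut},\qquad f\,e_t=e_{t^2}.
\end{equation}
This embeds $A\rtimes\Delta$ in $SO_{17}(\mb{C})$, since $\sum_t1/t=0$ and $f$ is a product of two $8$-cycles. Let $J$ be the image of $A\rtimes\mu_{17}$. The characters of $A$ on the lines $\mb{C}e_t$ are distinct and are permuted transitively, so $J$ is irreducible. A representation of $R_F$ is \emph{of type $J$} if it has dimension $17$ and its image is conjugate to $J$. Such a representation is irreducible and orthogonal.

Suppose $p$ is odd. The group $A\rtimes\Delta$ acts projectively on the functions on $\kappa(1)$: the factor $\kappa(1)$ by translations, its dual $\kappa(-1)$ by multiplication by characters, and $\Delta$ by permutations. Lift this to a representation of $\mr{Gal}(\bar{\mb{Q}}_p/\mb{Q}_p)$, and let $\rho$ be its restriction to $R_{\mb{Q}_p}$. Then $\rho$ is irreducible of dimension $p^N\ge27$, and its class is Galois invariant. Some commutator in $R_{\mb{Q}_p}$ acts on $\rho$ by a primitive $p$th root of unity. Hence $\rho^\vee$ is not a twist of $\rho$ by a character.

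\section{Packets}

Let $\Pi(G)$ be the set of irreducible smooth representations of $G(F)$, and $\Phi(G)$ the set of equivalence classes of relevant parameters.

\begin{definition}
A \emph{correspondence} consists of surjections $L:\Pi(G)\to\Phi(G)$ with finite fibers $\Pi_\phi$, for all $F$ and $G$, and of labellings of the tempered packets by representations of component groups as in [Ka1], with the following properties.
\begin{itemize}
\item[(P1)] For tori, $L$ is given by class field theory.
\item[(P2)] Borel's desiderata [Bo, 10.3] hold. That is, $L$ respects central characters, twists by characters, discreteness, temperedness, and homomorphisms with abelian kernel and cokernel. Also $L$ respects products, Weil restriction, isomorphisms of fields, and contragredients.
\item[(P3)] $L$ respects the Langlands classification and unitary induction of tempered representations. Every subquotient of the normalized parabolic induction of $\tau$ has the infinitesimal parameter of $L(\tau)$. For quasi-split $G$, all members of $\Pi_\phi$ are supercuspidal if and only if $\phi$ is discrete and trivial on $SL_2(\mb{C})$.
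\item[(P4)] For quasi-split $G$ and tempered $\phi$, the sum $S\Theta_\phi$ of the characters in $\Pi_\phi$, weighted by the dimensions of their labels, is stable. These sums span the stable combinations of tempered characters. The member with trivial label is the unique generic one for the chosen Whittaker datum.
\item[(P5)] The ordinary and twisted endoscopic character identities hold.
\end{itemize}
\end{definition}

We spell out (P5). Let $\theta$ be an automorphism of $G$ and $\mathbf{a}\in H^1(W_F,Z(\hat G))$. Let $(H,\mc{H},s,\xi)$ be an endoscopic datum for $(G,\theta,\mathbf{a})$ and $(H_1,\xi_1)$ a $z$-pair [KS, \S2]. Let $\psi:W'_F\to\mc{H}$ be such that $\phi_1=\xi_1\psi$ and $\phi=\xi\psi$ are tempered parameters. The automorphism $\sigma=\mr{Ad}(s)\hat\theta$ of $\mf{g}$ is semisimple and commutes with $W'_F$, and the Lie algebra attached to $H_1$ is $[\mf{g}^\sigma,\mf{g}^\sigma]$. The identity reads
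\[\mr{Trans}(S\Theta_{\phi_1})=\Theta(\phi,s).\]
Here $\Theta(\phi,s)$ is the combination of twisted characters of members of $\Pi_\phi$ given by evaluating their labels at $s\hat\theta$. In the twisted case we count the choice of intertwining operators as part of the labelling. Normalizations can be found in [Ka1] and [Ka3]. We need only the following features of them.
\begin{itemize}
\item[(a)] Labels are evaluated at elements $s\hat\theta$ that commute with $\phi$ up to a central cocycle, or at lifts of these to a central cover. Conjugating the pair $(\phi,s\hat\theta)$ by $\ms{G}$ does not change $\Theta(\phi,s)$.
\item[(b)] If $G$ is quasi-split and $\theta$ preserves a pinning, then $\Theta(\phi,s)\ne0$. If $\theta$ and $s$ are trivial, then every member of $\Pi_\phi$ occurs in $\Theta(\phi,s)$.
\end{itemize}
Cyclic base change is the case of $\mr{Res}_{E/F}G$ with $\theta$ a generator of $\mr{Gal}(E/F)$. The proof of Theorem 1.2 uses (P5) only in this case and for $\theta=1$.

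\section{The twist $\alpha$}

\subsection{Definition of $\alpha$}

To an action of $W'_F$ on $\mf{g}$ coming from a parameter we attach an element $z=z(\mf{g})$ of $\ms{G}$.

Suppose first that $\mf{g}$ is simple. Call it \emph{large} if it is $\mf{sl}(V)$, $\mf{sp}(V)$ or $\mf{so}(V)$ with $\dim V\ge17$. If $\mf{g}$ is not large, put $z=1$. If $\mf{g}$ is large, then $R_F$ acts by inner automorphisms, and we lift the action to $V$ by Lemma 2.2.

\emph{The case $p=2$.} Put $z=1$ unless $\mf{g}=\mf{so}(V)$. In that case let $b(V)$ be the number of constituents of type $J$ of the $R_F$-module $V$, counted with multiplicity. Let $\varepsilon$ generate the kernel of $Spin(V)\to SO(V)$, and put
\[z=\varepsilon^{b(V)}.\]

\emph{The case $p$ odd.} Put $z=1$ unless $R_F=R_{\mb{Q}_p}$. In that case write $V=V^+\oplus V^-\oplus V^0$, where $V^+$ collects the constituents that are twists of $\rho$ by characters, $V^-$ the twists of $\rho^\vee$, and $V^0$ the others. This does not depend on the lift. Fix once and for all a root of unity $\zeta$ of order $N$, and let $z_V$ act on the three summands by $\zeta,\zeta^{-1},1$. It has determinant one since $N\mid\dim\rho$, and it preserves the form on $V$ if there is one. Moreover $z_{V^\vee}$ is the contragredient of $z_V$. Let $z$ be the unique element of $\ms{G}$ of odd order that acts on $V$ as $z_V$.

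In general write $\mf{g}=\bigoplus_x\mf{g}_x$ with $\mf{g}_x$ simple, and let $W_{F_x}$ be the stabilizer of $\mf{g}_x$ in $W_F$. Put $z=(z_x)_x$, where $z_x$ is attached to the action of $W'_{F_x}$ on $\mf{g}_x$.

\begin{lemma}
We have $z^N=1$. The element $z$ is fixed by $W'_F$ and by every automorphism of $\mf{g}$ that commutes with $W'_F$. It depends only on the action of $I_F$ on $\mf{g}$ and the action of $W_F$ on the set of simple factors.
\end{lemma}

\begin{proof}
The element $z_x$ satisfies $z_x^N=1$ and is defined by the action of $R_{F_x}$ on $\mf{g}_x$ alone. The recipe respects isomorphisms of Lie algebras, and it respects conjugation by $\mr{Gal}(\bar{\mb{Q}}_p/\mb{Q}_p)$ since $\rho$ is Galois invariant. The claims follow by transport of structure.
\end{proof}

For a parameter $\phi$ we can therefore define a new parameter by
\[(\alpha\phi)(w)=z^{d(w)}\phi(w),\qquad w\in W'_F.\]
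By Lemma 4.1, $\alpha\phi$ has the same element $z$ as $\phi$. So $\alpha^N=1$, and $\alpha$ is a bijection.

\subsection{Compatibility with endoscopy}

\begin{prop}
Let $\sigma$ be a semisimple automorphism of $\mf{g}$ commuting with $W'_F$. Put $\mf{h}=[\mf{g}^\sigma,\mf{g}^\sigma]$, and let $z'$ be the image of $z(\mf{h})$ in $\ms{G}$. There is an element $h\in\ms{G}^\sigma$ such that
\[z'^{\,d(w)}=h^{-1}z^{d(w)}w(h)\qquad\text{for all }w\in W'_F.\]
\end{prop}

\begin{proof}
A \emph{block} will be a $\sigma$-orbit $X$ of simple factors of $\mf{g}$. Let $W_{F_X}$ be its stabilizer. The group $\ms{G}^\sigma$ is a product over the blocks. It contains $z$ and $z'$, and both are fixed by $W'_F$. We construct $h$ separately on each $W_F$-orbit of blocks.

Suppose $F_X$ is inactive, and let $u$ be $z$ or $z'$. Define $h_u$ on the orbit of $X$ by
\[(h_u)_{wX}=(u_{wX})^{-d(w)}.\]
This makes sense because $d$ vanishes modulo $N$ on $W_{F_X}$. We have $h_u^{-1}w(h_u)=u^{d(w)}$ on this orbit, so $h=h_z^{-1}h_{z'}$ works.

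Suppose $F_X$ is active. We will show that $z_X=z'_X$, so that $h=1$ works. We may assume that $X$ is the only block and $F=F_X$. Choose $x\in X$ and let $\tau$ be the automorphism $\sigma^{|X|}$ of $\mf{g}_x$. Projection identifies $\ms{G}^\sigma$ with $\ms{G}_x^\tau$, and we must show that $z'=z_x$.

The group $W_F$ permutes $X$ through powers of the cycle $\sigma$. So $F_x/F$ is cyclic, and by Lemma 2.2 the group $R=R_F$ equals $R_{F_x}$. For $w\in W_F$, some $\tilde w=\sigma^{-i}w$ stabilizes $\mf{g}_x$. It commutes with $\tau$, and it conjugates the action of $r\in R$ into that of $wrw^{-1}$.

If $\mf{g}_x$ is not large, then $\mf{h}$ has no large factor and $z'=z_x=1$. Indeed, a large algebra has no nontrivial representation of dimension at most $16$, which settles the classical case. It has rank at least $8$, with equality only for $\mf{so}_{17}$. So the only exceptional algebra to consider is $\mf{e}_8$, where $\tau$ is inner and $\mf{h}$ is simply laced.

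Let $\mf{g}_x$ be large, with standard representation $V$. If $\tau$ is an outer automorphism of $\mf{sl}(V)$, it is minus the adjoint for a nondegenerate bilinear form, and we define $s\in GL(V)$ by $\langle v,v'\rangle=\langle v',sv\rangle$. Otherwise write $\tau=\mr{Ad}(s)$ with $s$ in $GL(V)$, $Sp(V)$ or $O(V)$. In all cases $s$ is semisimple. Let $V_t$ be its eigenspaces. Each large factor of $\mf{h}$ has some $V_t$ as its standard representation, as follows.
\begin{itemize}
\item If $\tau$ is an inner automorphism of $\mf{sl}(V)$, then $\mf{h}=\bigoplus_t\mf{sl}(V_t)$.
\item Otherwise $\mf{g}_x^\tau$ is the sum of the orthogonal or symplectic algebras of $V_1$ and $V_{-1}$, and of one copy of $\mf{gl}(V_t)$, acting on $V_t\oplus V_{1/t}\cong V_t\oplus V_t^\vee$, for each pair $t\ne1/t$.
\end{itemize}
If $p=2$ and $\mf{g}_x$ is not orthogonal, then $z'$ acts trivially on $V$, so $z'=1=z_x$. We exclude this case from now on.

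We claim that $R$ preserves each $V_t$. It commutes with $\tau$, so $rsr^{-1}=\eta(r)s$ for a character $\eta$ of $R$. If $\mf{g}_x$ is orthogonal or symplectic then $\eta^2=1$, and so $\eta=1$. If $\tau$ is an outer automorphism of $\mf{sl}(V)$, then $R$ preserves the form up to scalars, and again $\eta=1$. In the remaining case $p$ is odd. Let $w\in W_F$ have $d(w)=f_F$. Then $\tilde w^2$ is inner and commutes with $\mr{Ad}(s)$, so $\eta$ is invariant under $w^2$. Thus $\eta^{q_F^2}=\eta$, and $\eta=1$ because $F$ is active. This proves the claim.

It follows that $R$ stabilizes each large factor $\mf{h}_y$ of $\mf{h}$. Hence $R_{F_y}=R$, and $z(\mf{h}_y)$ is computed from the $R$-submodule $V_t$ of $V$.

Let $p=2$ and $\mf{g}_x=\mf{so}(V)$. Since $V_{1/t}$ is dual to $V_t$, we have
\[b(V)\equiv b(V_1)+b(V_{-1})\pmod2.\]
Also $b(V_{\pm1})=0$ if $\dim V_{\pm1}<17$, and $Spin(V_{\pm1})\to Spin(V)$ sends $\varepsilon$ to $\varepsilon$. Therefore $z'=z_x$.

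Let $p$ be odd. We may assume $R=R_{\mb{Q}_p}$. Then $z_V=\bigoplus_tz_{V_t}$, and $z_{V_t}=1$ if $\dim V_t<17$. When $V_{1/t}$ is paired with $V_t$, it is a twist of $V_t^\vee$ as an $R$-module, so $z_{V_{1/t}}$ is the contragredient of $z_{V_t}$. Hence $z'$ acts on $V$ as $z_V$. It has odd order, so $z'=z_x$.
\end{proof}

\begin{theorem}
If $L$ is a correspondence, then so is $L'=\alpha\circ L$.
\end{theorem}

\begin{proof}
By Lemma 4.1, an element $s\hat\theta$ commutes with $\phi$ up to a central cocycle if and only if it commutes with $\alpha\phi$ up to the same cocycle. In particular $\phi$ and $\alpha\phi$ have the same centralizer, so $\alpha$ preserves relevance and discreteness. We give $\Pi'_{\alpha\phi}=\Pi_\phi$ its old labelling. Thus
\[S\Theta'_{\alpha\phi}=S\Theta_\phi,\qquad\Theta'(\alpha\phi,s)=\Theta(\phi,s).\]
Since $z$ has finite order, $\alpha$ preserves temperedness. Properties (P1) and (P4) are now clear.

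The element $z$ lies in $\ms{G}$ and depends only on the action on $\mf{g}$. So $\alpha$ does not change the central character, and it commutes with central twists and with every map of $L$-groups that induces an isomorphism on $\mf{g}$. The latter include the Chevalley involution and the duals of the homomorphisms in (P2). As $z$ is defined factor by factor and $d$ does not depend on $F$, the map $\alpha$ commutes with products, Weil restriction and isomorphisms of fields. This gives (P2).

The map $\alpha$ does not change the restriction to $SL_2(\mb{C})$, and $\lambda_{\alpha\phi}=\alpha\lambda_\phi$. For a Levi subgroup $M$, apply Proposition 4.2 to $\sigma=\mr{Ad}(s)$, where $s\in Z(\hat M)^{W_F}$ has centralizer $\hat M$. It shows that $\alpha$ commutes with ${}^LM\to{}^LG$ on equivalence classes. This gives (P3).

Finally let $\psi,\phi_1,\phi,\sigma$ be as in (P5), and put $\psi'=z(\mf{h})^d\psi$. The map $\psi\mapsto\psi'$ is a bijection, so it suffices to prove the identity for $L'$ at $\psi'$. We have $\xi_1\psi'=\alpha\phi_1$. By Proposition 4.2, $\xi\psi'=h^{-1}(\alpha\phi)h$ with $h\in\ms{G}^\sigma$, and such an $h$ commutes with $s\hat\theta$ and with its lifts. By (a),
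\[\mr{Trans}(S\Theta'_{\xi_1\psi'})=\mr{Trans}(S\Theta_{\phi_1})=\Theta(\phi,s)=\Theta'(\alpha\phi,s)=\Theta'(\xi\psi',s).\qedhere\]
\end{proof}

The proof treats each property separately. It therefore applies equally to correspondences that are known only for some groups, or with only some of the properties.

\section{A second correspondence}

In Sections 5.1 and 5.2 we take $p=2$.

\subsection{Conjugacy element by element}

\begin{lemma}
Let $n\in O_{17}(\mb{C})$ normalize $J$ and act on $J/A=\mu_{17}$ by $t\mapsto t^{2^i}$, with $i$ odd. Then both $1$ and $-1$ are eigenvalues of $n$.
\end{lemma}

\begin{proof}
The element $nf^{-i}$ normalizes $J$ and acts trivially on $J/A$. By Sylow's theorem, after multiplication by an element of $A$ it centralizes $\mu_{17}$. It then permutes the lines $\mb{C}e_t$ by a translation. After multiplication by an element of $\mu_{17}$ it is diagonal, and hence equal to $\pm1$. So $n\in\pm Jf^i$. Since $2^i\not\equiv1$ modulo $17$, conjugation by $\mu_{17}$ brings $n$ to the form $\pm af^i$ with $a\in A$.

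The permutation $f^i$ has two cycles of length $8$ on $\mu_{17}\setminus\{1\}$, and they are the Galois orbits over $\mb{F}_2$. The two sums of $1/t$ over these cycles lie in $\mb{F}_2$ and add up to $1$. So one cycle $\Omega$ has $\sum_{t\in\Omega}1/t=0$, and then
\[\prod_{t\in\Omega}(-1)^{\mr{Tr}(a/t)}=1.\]
On the span of the $e_t$ with $t\in\Omega$, the characteristic polynomial of $\pm af^i$ is therefore $T^8-1$.
\end{proof}

Let $S_\phi$ denote the centralizer of $\phi$ in $\hat G$.

\begin{prop}
For every parameter $\phi$ and every representation $r$ of ${}^LG$, we have $r\circ\alpha\phi\cong r\circ\phi$ as representations of $S_\phi\times W'_F$. The same holds after restriction to $W'_E$, for any $E\supset F$ and any representation $r$ of $\hat G\rtimes W_E$.
\end{prop}

\begin{proof}
Both sides are semisimple, so we compare traces. Let $g=s\phi(w)$ with $s\in S_\phi$ and $w\in W'_F$. By the Jordan decomposition we may assume that $g$ acts semisimply on $\mf{g}$. We show that $z^{d(w)}g$ is conjugate to $g$ under $\ms{G}$. There is nothing to prove if $d(w)$ is even. For $d(w)$ odd we need $h\in\ms{G}$ with $g(h)=zh$.

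Consider a $g$-orbit of $k$ simple factors on which $z$ is nontrivial, and let $\mf{g}_x$ be one of them. It suffices to find $h_x\in\ms{G}_x$ with $g^k(h_x)=\varepsilon^kh_x$, for we can then give $h$ the components $g^i(\varepsilon^ih_x)$, $0\le i<k$. If $k$ is even take $h_x=1$. If $k$ is odd, replace $g$ by $g^k$ and $F$ by $F_x$. We are reduced to the case $\mf{g}=\mf{so}(V)$ with $b(V)$ and $d(w)$ odd.

Represent $g$ by an element of $O(V)$. By the uniqueness in Lemma 2.2(iii), it conjugates the action of $r\in R_F$ on $V$ into that of $wrw^{-1}$. So it permutes the isomorphism classes of type $J$ that occur in $V$ with odd multiplicity. Their number is odd, so one of them, say $\rho_0$, has an orbit of odd length $m$.

The $\rho_0$-isotypic part of $V$ is a tensor product $\rho_0\otimes U$ of orthogonal spaces, with $\dim U$ odd. On it $g^m$ acts as $n\otimes u$, where $u\in O(U)$ and $n\in O_{17}(\mb{C})$ normalizes $J$. By Lemma 2.2(i), $n$ acts on $J/A$ as the $2^{md(w)}$-th power. By Lemma 5.1, $n$ has both eigenvalues $\pm1$. Since $\dim U$ is odd, $u$ has one of them. So $g^m$ has both on $\rho_0\otimes U$. Now $g$ permutes $m$ isotypic parts cyclically, so all $m$th roots of $1$ and $-1$ are eigenvalues of $g$. As $m$ is odd, these include $1$ and $-1$.

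Since $g$ is semisimple, there are unit vectors $v_\pm\in V$ with $gv_\pm=\pm v_\pm$. Their product $h=v_+v_-$ in the Clifford algebra lies in $Spin(V)$, and $g(h)=-h=\varepsilon h$.
\end{proof}

\subsection{Main theorem}

\begin{theorem}
Let $p=2$, let $L$ be a correspondence, and put $L'=\alpha\circ L$.
\begin{itemize}
\item[(i)] $L'$ is a correspondence with the same local factors as $L$.
\item[(ii)] $L'(\pi)=L(\pi)$ if $L(\pi)$ is tame, or if the element $\varepsilon$ of each large orthogonal factor of $\mf{g}$ has trivial image in $\hat G$.
\item[(iii)] There is a supercuspidal representation $\pi$ of $GSp_{16}(\mb{Q}_2)$ with
\[L'(\pi)=L(\pi\otimes(\chi\circ\mr{sim}))\ne L(\pi),\]
where $\chi$ is the unramified quadratic character.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is Theorem 4.3 and Proposition 5.2. For a tame parameter the groups $R_{F_x}$ have abelian image in $O(V)$, so $z=1$. The rest of (ii) is immediate.

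For (iii), Lemma 2.3 and \eqref{eq:J} give a homomorphism $W_{\mb{Q}_2}\to SO_{17}(\mb{C})$ whose restriction to $R_{\mb{Q}_2}$ is of type $J$. Lift it to a parameter $\phi$ with values in $GSpin_{17}(\mb{C})$, the dual group of $GSp_{16}$. Here $b(V)=1$, so $\alpha\phi$ is the twist of $\phi$ by $\chi$. An element conjugating $\phi$ to $\alpha\phi$ would have image in $SO_{17}(\mb{C})$ commuting with $J$. By Schur's lemma it would be central, which is impossible. So $\phi$ and $\alpha\phi$ are inequivalent. Likewise $S_\phi$ is the center, so $\phi$ is discrete. By (P3), $\Pi_\phi$ consists of supercuspidal representations, and (iii) follows from (P2).
\end{proof}

This proves Theorem 1.1. The conjectural formulas for Plancherel measures and formal degrees, the Scholze--Shin equations and the Kottwitz conjecture involve $\phi$ only through centralizers, labels and the representations in Proposition 5.2. So each of them holds for $L'$ if it holds for $L$. Since $J$ consists of rational matrices, $\alpha$ commutes with $\mr{Aut}(\mb{C})$. It also commutes with Deligne's isomorphisms between the Weil groups of close fields, as these preserve inertia and $d$. The excursion operators of [FS], which involve several elements of the Weil group at a time, do separate $\phi$ from $\alpha\phi$.

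\subsection{Odd residual characteristic}

\begin{theorem}
Let $p$ be odd, let $L$ be a correspondence, and let $N=p^j$ with $j\ge1$. There are a correspondence $L'$ and a supercuspidal representation $\pi$ of $GL_{p^N}(\mb{Q}_p)$ such that $L(\pi)$ and $L'(\pi)$ become equivalent over an unramified extension only if $N$ divides its degree.
\end{theorem}

\begin{proof}
Take $L'=\alpha\circ L$, and let $L(\pi)$ be the extension $V$ of $\rho$ to $W_{\mb{Q}_p}$ from Section 2.3. Then $L'(\pi)=V\otimes\zeta^d$. As $V$ is irreducible on inertia, the two are isomorphic over an unramified extension $F$ only if $\zeta^{f_F}=1$.
\end{proof}

\section{Comparison of two correspondences}

From now on $p$ is arbitrary, and $\ell$ may denote any prime.

\subsection{A fixed point lemma}

\begin{lemma}
Let $\Gamma\subset\mr{Aut}(\mf{g})$ be a finite solvable group. Let $O$ be a normal subgroup of order prime to $\ell$ such that $\Gamma/O$ is an $\ell$-group. If $O$ fixes an element of order $\ell$ in the center of $\ms{G}$, then $\ms{G}_{ad}^\Gamma\ne1$.
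\end{lemma}

\begin{proof}
We first show that if $O$ acts on a complex reductive group $H$ with $|\pi_0(H)|$ prime to $\ell$, then $|\pi_0(H^O)|$ is prime to $\ell$. Fixed point groups of finite groups are reductive, so by induction we may assume that $O$ has prime order. We may also assume that $H$ is connected. Its universal cover is the product of a vector group and a simply connected semisimple group. The fixed points of $O$ in the cover are connected, by Steinberg's theorem [St, Thm. 8.1]. Hence $\pi_0(H^O)$ embeds in $H^1(O,\pi_1(H))$, which is killed by $|O|$.

It follows that the given central element lies in the identity component of $\ms{G}^O$. So the identity component $C$ of $\ms{G}_{ad}^O$ is a nontrivial reductive group, and has Euler characteristic $0$. The $\ell$-group $\Gamma/O$ acts on $C$, so the Euler characteristic of $C^\Gamma$ is divisible by $\ell$. Therefore $C^\Gamma$ is not a point.
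\end{proof}

\subsection{The bijection $\beta$}

Let $L$ and $L'$ be two correspondences and let $G$ be quasi-split. By (P4), the tempered packets are the minimal supports of nonzero stable combinations of tempered characters. So they are the same for $L$ and $L'$. Define a bijection $\beta$ of the tempered parameters by $\Pi'_{\beta\phi}=\Pi_\phi$. Then $S\Theta'_{\beta\phi}$ is a nonzero multiple of $S\Theta_\phi$.

By (P2), $\beta$ commutes with products, Weil restriction, and surjections of dual groups with central kernel. It preserves the image of $\phi$ in $H^1(W_F,\hat G/\hat G_{der})$, since this is determined by the central character.

It also commutes with endoscopic transfer when $\theta$ preserves a pinning. Indeed, in the notation of (P5), $\beta\phi_1$ has the same central character as $\phi_1$. It is therefore of the form $\xi_1\psi'$ with $\xi\psi'$ tempered. By (b), the transfer of $S\Theta_{\phi_1}$ is nonzero, and it is supported on both $\Pi_{\xi\psi}$ and $\Pi'_{\xi\psi'}$. Twisted characters are linearly independent, so $\beta(\xi\psi)=\xi\psi'$. Here the class of $\xi_1\psi'$ determines $\psi'$ up to $\hat H$-conjugacy, because the kernel of $H_1\to H$ is an induced torus. In particular, $\beta$ commutes with restriction to $W'_E$ when $E/F$ is cyclic.

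Write $\phi\approx\phi'$ if the two parameters become equivalent over an unramified extension of $p$-power degree. Below, $\sim$ stands for either equivalence or $\approx$.

Let $Z$ be the center of $\ms{G}$ and $\ms{T}$ the maximal torus of a Galois stable pinning. Let $G_0$ be the quasi-split group dual to $\hat G_0=(\ms{G}\times\ms{T})/Z$, with $Z$ embedded antidiagonally. The center of $\hat G_0$ is $\ms{T}$, and $\hat G_0/\ms{G}=\ms{T}/Z$. For every $E\supset F$ the sequence
\begin{equation}\label{eq:Z}
1\longrightarrow H^1(W_E,Z)\longrightarrow H^1(W_E,\ms{T})\longrightarrow H^1(W_E,\ms{T}/Z)
\end{equation}
is exact. Indeed, $W_E$ permutes the simple roots, so $(\ms{T}/Z)^{W_E}$ is connected and the connecting map vanishes on it.

\begin{lemma}
Let $\phi$ be a tempered parameter of $G$. There is a parameter $\phi_0$ of $G_0$ with the same action on $\mf{g}$. If $\beta\phi_0\sim\phi_0$, then $\beta\phi\sim\phi$.
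\end{lemma}

\begin{proof}
The parameter $\phi_0$ exists by Labesse's theorem. After an unramified base change we may assume that $\beta\phi_0=\phi_0$. The fiber product $\hat G_1$ of $\hat G$ and $\hat G_0$ over $\ms{G}_{ad}$ is connected, with derived group $\ms{G}$ and center $Z(\hat G)\times\ms{T}$. The pair $(\phi,\phi_0)$ is a parameter for it. Since $\beta$ commutes with the two projections, we may write $\beta(\phi,\phi_0)=(a\phi,\phi_0)$ for a cocycle $a$ in $Z(\hat G)$, and $\beta\phi=a\phi$. The class of $(a,1)$ dies in $H^1(W_F,\hat G_1/\ms{G})$, so it comes from $H^1(W_F,Z)$. Its second component is trivial, so it is trivial by \eqref{eq:Z}.
\end{proof}

\subsection{Minimal counterexamples}

Let $\mc{C}$ be one of the following classes of tempered parameters of quasi-split groups over all fields: all of them, the tame ones, or those of groups whose Weyl group has order prime to $p$. For $\Gamma=\Gamma_\phi$, let $\Gamma_0$ and $\Gamma_1$ be the images of $I_F$ and $P_F$.

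\begin{prop}
We have $\beta\phi\approx\phi$ for every tempered $\phi$. If $\beta$ is not the identity on $\mc{C}$, then $\mc{C}$ contains a parameter $\phi$, trivial on $SL_2(\mb{C})$, such that
\begin{itemize}
\item[(i)] $G=G_0$, $\mf{g}$ is simple, $\Gamma$ is finite, and $\ms{G}_{ad}^\Gamma=1$;
\item[(ii)] $\Gamma^{ab}$ is a $p$-group, $\Gamma_1\ne1$, and $p$ divides $|Z|$;
\item[(iii)] $\beta\phi=a\phi$, where $a\in H^1(W_F,Z)$ is nontrivial and is split by the unramified extension of degree $p$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose $\beta\phi\not\sim\phi$ for some $\phi\in\mc{C}$. Choose $\phi$ with $\dim\mf{g}$ minimal, and subject to that with $|\Gamma|$ minimal. By (P1), $\mf{g}\ne0$. By Lemma 6.2 we may take $G=G_0$. This group is a product of Weil restrictions of groups with simple $\mf{g}$, so $\mf{g}$ is simple by minimality.

\emph{Step 1: $\phi$ is discrete and trivial on $SL_2(\mb{C})$.} Otherwise, by (P3), $\Pi_\phi$ contains a subquotient of the induction of a supercuspidal representation $\tau$ of a proper Levi subgroup. The parameter $L(\tau)$ lies in $\mc{C}$, so $L(\tau)\sim L'(\tau)$. Hence $\lambda_\phi\sim\lambda_{\beta\phi}$, which contradicts Lemma 2.1.

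It follows that $\ms{G}_{ad}^\Gamma$ is finite. Some power of a Frobenius element has its image in this group, so $\Gamma$ is finite.

\emph{Step 2: $\ms{G}_{ad}^\Gamma=1$.} Otherwise lift a nontrivial element to $s\in\hat G$. It is semisimple and commutes with $\phi$ up to a central cocycle. Let $\hat H$ be its connected centralizer and $\mc{H}=\hat H\cdot\phi(W_F)$. This is an endoscopic datum with $\theta=1$ through which $\phi$ factors. The resulting parameter $\phi_1$ lies in $\mc{C}$ and has a smaller Lie algebra. So $\beta\phi_1\sim\phi_1$, and hence $\beta\phi\sim\phi$, a contradiction.

\emph{Step 3: $\beta\phi$ is a central twist of $\phi$.} The group $\Gamma$ is solvable and nontrivial. Let $E$ run over the extensions of $F$ given by its quotients of prime order. By minimality, $\phi\sim\beta\phi$ over each $E$. If $\sim$ is $\approx$, it follows that $p\nmid|\Gamma/\Gamma_0|$. In that case we replace $F$ by an unramified extension of large $p$-power degree, which does not change $\Gamma$. So in both cases we may assume that $\phi$ and $\beta\phi$ are equivalent over each $E$.

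Fix $E$ and a generator $\gamma$ of $\mr{Gal}(E/F)$. Represent $\beta\phi$ by $c\phi$, where $c$ is a cocycle of $\mr{Gal}(E/F)$ with values in the centralizer $S$ of $\phi(W_E)$. Let $\bar S$ be the image of $S$ in $\ms{G}_{ad}$. By Step 2, the morphism $x\mapsto x^{-1}\gamma(x)$ from $\bar S$ to itself is injective. It is therefore surjective, by the Ax--Grothendieck theorem. After conjugating by $S$ we may thus assume that $c$ is central. So $\beta\phi=a\phi$ for a nontrivial class $a\in H^1(W_F,\ms{T})$ that is trivial on $W_E$.

By Step 2 the group $H^1(W_F,\ms{T})$ acts freely on the class of $\phi$, so $a$ does not depend on $E$. Its image in $H^1(W_F,\ms{T}/Z)$ is trivial. By \eqref{eq:Z} for $F$ and for $E$, it comes from $H^1(\mr{Gal}(E/F),Z^{W_E})$. So $a$ has prime order $\ell=[E:F]$, and $\ell$ divides $|Z^{W_E}|$. As this holds for every $E$, the group $\Gamma^{ab}$ is an $\ell$-group.

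\emph{Step 4: the structure of $\Gamma$.} Suppose $\Gamma$ had a normal subgroup $O$ of order prime to $\ell$ and of $\ell$-power index. Then $O$ would lie in the image of $W_E$ and would fix $Z^{W_E}$. Lemma 6.1 would contradict Step 2. So there is no such $O$.

Now $\Gamma/\Gamma_0$ is an $\ell$-group and $\Gamma_0/\Gamma_1$ is cyclic. If $\ell\ne p$ or $\Gamma_1=1$, we could take for $O$ the preimage in $\Gamma_0$ of the prime-to-$\ell$ part of $\Gamma_0/\Gamma_1$. Hence $\ell=p$ and $\Gamma_1\ne1$. If $\Gamma=\Gamma_0$, then $\Gamma/\Gamma_1$ is abelian of order prime to $p$, hence trivial, and we could take $O=1$. Hence $p$ divides $|\Gamma/\Gamma_0|$.

When $\sim$ is $\approx$ this contradicts Step 3, which proves the first assertion. When $\sim$ is equivalence, the unramified extension of degree $p$ is one of the fields $E$, and we have proved (i)--(iii).
\end{proof}

\section{When the correspondences agree}

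\begin{prop}
If $p$ is odd and $L$, $L'$ have the same local factors, then $\beta$ is the identity.
\end{prop}

\begin{proof}
Otherwise take $\phi$ as in Proposition 6.3. Since $p$ divides $|Z|$, either $\mf{g}=\mf{sl}_n$, or $p=3$ and $\mf{g}=\mf{e}_6$. The group $\Gamma$ has no subgroup of index two, so $\Gamma\subset\ms{G}_{ad}$ and $G$ is split. Let $V$ be the standard representation of $\ms{G}$, of dimension $n$ or $27$. It is faithful, and it extends to $\hat G_0$. Viewing $V$ as a representation of $W_F$ through $\phi$, we get
\[V\cong V\otimes\chi\]
for an unramified character $\chi$ of order $p$. For $\mf{sl}_n$, such an isomorphism gives a nontrivial element of $\ms{G}_{ad}^\Gamma$, a contradiction.

Let $\mf{g}=\mf{e}_6$. The isomorphism shows that $V$ is induced from the unramified cubic extension. So $V$ is a sum of three subspaces of dimension $9$ that are stable under the preimage of $\Gamma_0$ in $\ms{G}$. Put $e=|\Gamma_0/\Gamma_1|$. Since $\Gamma^{ab}$ is a $3$-group, the $3$-group $\Gamma/\Gamma_0$ acts nontrivially on each quotient of $\Gamma_0/\Gamma_1$ of prime order. So every prime factor of $e$ is $1$ modulo $3$, and is either $7$ or at least $13$.

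Let $B$ be a minimal normal subgroup of $\Gamma$ inside the center of $\Gamma_1$. It is a simple $\mb{F}_3[\Gamma]$-module. We have $B^{\Gamma_0}=1$, since otherwise $\Gamma/\Gamma_0$ would fix a nontrivial element of $B$. So $\Gamma_0$ induces on $B$ an automorphism of prime order at least $7$.

Let $\tilde B\subset\ms{G}$ be the preimage of $B$. The commutator pairing $B\times B\to Z$ is $\Gamma$-invariant, so it is nondegenerate or trivial. In the first case the irreducible $\tilde B$-submodules of $V$ have dimension $|B|^{1/2}\le9$. But the orders of $Sp_2(\mb{F}_3)$ and $Sp_4(\mb{F}_3)$ have no prime factor above $5$. Hence $\tilde B$ is abelian, and the $\Gamma_0$-orbits of its weights in $V$ have at most $9$ elements.

The characters of $\tilde B$ that agree on $Z$ with the central character of $V$ form a torsor under the dual $B^*$. The group $\Gamma_1$ acts on this torsor by translations, through a $\Gamma$-submodule of $B^*$. If that submodule were $B^*$ we would have $|B|\le9$, which is impossible because $|GL_2(\mb{F}_3)|=48$. So $\Gamma_1$ centralizes $\tilde B$. As $e$ is prime to $3$, we get a $\Gamma_0$-equivariant splitting $\tilde B\cong Z\times B$.

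The weights of $B$ in $V$ generate $B^*$. Their orbits have size dividing $e$ and at most $9$, hence of size $1$ or $7$. So a generator of $\Gamma_0/\Gamma_1$ acts on $B$ with order $7$. Since $3$ has order $6$ modulo $7$, the rank of $B$ is at least $6$, and $\tilde B$ is elementary abelian of rank at least $7$. But an elementary abelian $3$-subgroup of the simply connected group $E_6(\mb{C})$ has rank at most $6$ [Gr].
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
By the Langlands classification we may assume that $\pi$ is tempered. Put $\phi=L(\pi)$, and view it as a parameter of the quasi-split inner form of $G$. By (P5) and (b), $\pi$ occurs in the transfer of $S\Theta_\phi$ to $G$. This is a multiple of the transfer of $S\Theta'_{\beta\phi}$, so $L'(\pi)=\beta\phi$.

Part (i) is now the first assertion of Proposition 6.3. Part (ii) follows from Proposition 6.3(ii), because a tame parameter has $\Gamma_1=1$ and $|Z|$ divides the order of the Weyl group. Part (iii) is Proposition 7.1.
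\end{proof}

\end{document}
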